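\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}
\newcommand{\tC}{\widetilde C}
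\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}

\title{Homology of Hilbert schemes of curves with arbitrary planar singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the homology groups of the Hilbert schemes of points of every reduced complex projective curve with planar singularities. To each singular point we attach a finite complex of free modules over a polynomial ring, built from its Puiseux data by an explicit algebraic rule. The homology is the derived tensor product of these complexes with the homology of the symmetric powers of the normalization. Purity is not assumed, and the Tor degree records the weights. The same complexes compute the homology of punctual Hilbert schemes, and of affine Springer fibers for $GL_N$ with arbitrary ramification. As an example we prove Kivinen's conjecture for the curves $z^N=t^{hN}$.
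\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Fix a reduced projective curve $C$ over $\C$ with planar singularities. Our aim is to compute
\[
V(C)=\bigoplus_{n\geq0}H_*(C^{[n]}),
\]
which is bigraded by the number of points and the homological degree. Coefficients are taken in $\kk=\overline{\Q}_\ell\cong\C$. For integral $C$, the papers \cite{MY,MS,R} express $V(C)$ through the homology of the compactified Jacobian, and \cite{MSV} treats reducible curves. These results leave open what the homology of the compactified Jacobian is. Kivinen \cite{K1} constructed an action on $V(C)$ of an algebra $A$ with generators $x_i,d_i,\mu_\pm$. Here $x_i$ adds a fixed smooth point of the $i$th component, $d_i$ is the corresponding Gysin map, and $\mu_\pm$ are Nakajima correspondences. He determined the module $V(C)$ for two lines in the plane.

Explicit computations since then have rested on purity. They include the equivalued case \cite{GKM2,K2,BHM}, pure unramified affine Springer fibers \cite{GKM1,Tu}, and generic branches \cite{DS}. For more general singularities there are results on point counts and motivic classes \cite{KT,O,Mot}. Without purity, such results do not determine the Betti numbers.

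We compute the homology groups for all singularities. Let $\tC$ be the normalization of $C$. By Macdonald's theorem, $V(\tC)$ is the free graded commutative algebra on $H_*(\tC)$. A point $c\in\tC$ gives two operators on it: $x_c$ multiplies by the class of $c$, and $d_c$ differentiates with respect to the fundamental class of the component of $c$. Their bidegrees are $(1,0)$ and $(-1,-2)$. For a singular point $p$ put
\[
R_p=\kk[x_c,d_c: c\in\tC\text{ over }p].
\]
In Definition \ref{def:K} we write down a complex $K_p$ of bigraded $R_p$-modules. It is an iterated derived tensor product of spaces of matrices of rational functions, with one factor for each Puiseux exponent. Its only inputs are the Puiseux exponents and the contact orders of the branches at $p$. Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Each $K_p$ is quasi-isomorphic to a finite complex of free $R_p$-modules of finite rank.
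\begin{enumerate}
\item Put $R=\bigotimes_pR_p$ and $K=\bigotimes_pK_p$, over the singular points of $C$. There is an isomorphism
\[
V(C)\cong\bigoplus_i\Tor_i^R\big(V(\tC),K\big)
\]
which commutes with the operators $x$ and $d$ of every component. The part of $\Tor_i$ of bidegree $(n,w)$ lies in $H_{w+i}(C^{[n]})$, and for Deligne's weight filtration
\[
\dim\gr^W_{-w}H_{w+i}(C^{[n]})=\dim\Tor^R_i\big(V(\tC),K\big)_{n,w}.
\]
\item The same formulas hold for the punctual Hilbert schemes $C_p^{[n]}$, with $\Tor_i^{R_p}(\kk[x],K_p)$ on the right. Here $\kk[x]$ is the quotient of $R_p$ by all the $d_c$.
\item Let $\gamma\in\mathfrak{gl}_N(\C[[t]])$ be regular semisimple and topologically nilpotent, and let $p$ be the germ of its spectral curve. The homology of the affine Springer fiber $\Sp_\gamma$ is $\bigoplus_i\Tor_i^{R_p}(\kk[x^{\pm1}],K_p)$.
\end{enumerate}
\end{theorem}

\begin{remark}
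An ideal of colength $n$ in $\C[[t,z]]$ contains $(t,z)^n$. So part (2) also computes the punctual Hilbert schemes of a nonreduced germ, through a reduced germ with the same jet.
\end{remark}

Section \ref{sec:geometry} contains the linear algebra we need. In Section \ref{sec:def} we define $K_p$ and recall a formalism of sheaves on stacks of infinite type. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. The homology of $C^{[n]}$ comes from a universal sheaf on the stack of pairs (matrix, vector) over $\C((t))$. Following the Puiseux expansion term by term, we resolve this sheaf by sheaves of the same kind for smaller groups, until the group is a torus. The Ext groups between these sheaves are pure whether or not the Hilbert schemes are, and this makes the procedure algebraic.

In Section \ref{sec:example} we evaluate the formula for the curves that motivated \cite{K1}, and obtain the statement conjectured in \cite[\S1.3]{K2}.

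\begin{theorem}\label{thm:example}
Suppose $C$ has $N$ smooth rational components and a single singular point, of type $z^N=t^{hN}$. Then, as a bigraded $A$-module,
\[
V(C)\cong\frac{\kk[x_1,\dots,x_N,y_1,\dots,y_N]}{\sum_{i<j}\sum_{k=1}^h(x_i-x_j)^k\ker(\partial_{y_i}-\partial_{y_j})^k},
\]
where $d_i=\partial_{y_i}$, $\mu_+=\sum y_i$ and $\mu_-=\sum\partial_{x_i}$.
\end{theorem}

Several ideas in the proof come from elsewhere. The categories of Section \ref{sec:def} are versions of Webster's extension \cite{W} of the Coulomb branch algebras of \cite{BFN}. Such algebras were shown to act on Hilbert schemes of curves in \cite{GK}, following \cite{HKW}. Bimodules relating $\Sp_\gamma$ and $\Sp_{t\gamma}$ appear in \cite{GKO}. Proposition \ref{prop:depth} is an analogue for sheaves of the homogeneity theorems of Waldspurger and DeBacker \cite{Wa,DB}. Induction along the Puiseux expansion is used for orbital integrals in \cite{KT}, following Waldspurger.

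\begin{remark}
The conjecture of \cite{ORS}, in the form quoted in \cite{K1}, identifies $\bigoplus_nH^*(C_p^{[n]})$ with the lowest row of the HOMFLY-PT homology of the link. Su \cite{Su} has disproved the version with weight polynomials, by finding odd classes for a branch with two Puiseux pairs. So the homology groups themselves are needed, and Theorem \ref{thm:main} supplies them. We do not compare $K_p$ with link homology here. We also do not describe $\mu_\pm$ on the Tor groups, except in Theorem \ref{thm:example}.
\end{remark}

\section{Geometry of lattices and nilpotent pairs}\label{sec:geometry}

\subsection{Frames and norms}
Write $F_b=\C((t^{1/b}))$ and $F=F_1$. Valuations are normalized so that $t$ has valuation $1$.

\begin{definition}
A {\em frame} consists of a finite product $E$ of fields $F_b$, a faithful finitely generated $E$-module $U$, and a basis of each summand of $U$ over the corresponding field. We list all the basis vectors as $e_1,\dots,e_N$. We write $i\sim j$ if $e_i$ and $e_j$ lie in the same summand, $F_{b_i}$ for the field acting on $e_i$, and $\Gamma_i=\frac1{b_i}\Z$.
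\end{definition}

Given a frame, let $G=\Aut_E(U)$ be the loop group, $\fg=\End_E(U)$, and $T\cong\mathbb G_m^N$ the diagonal torus. The matrix units are $e_{ij}$ for $i\sim j$. We write $H_T^*(\mathrm{pt})=\kk[u]=\kk[u_1,\dots,u_N]$, where $u_i$ is the weight of $e_i$. Let $W$ be the group of isometries of $\R^N$ generated by the translations in $\prod\Gamma_i$ and the permutations preserving each class of $\sim$. It acts on $\kk(u)$ through the permutations, and $W_\alpha$ denotes the stabilizer of a point $\alpha$.

For $\alpha\in\R^N$ and $s\in\R$, let $\Lambda^\alpha_s\subset U$ be the closed span of the vectors $t^ae_i$ with $a+\alpha_i\geq s$. An {\em $E$-norm} is a $G$-translate of some filtration $\Lambda^\alpha_\bullet$. Equivalently, it is a decreasing left continuous filtration by lattices which is compatible with the summands of $U$ and satisfies $t^{1/b}\Lambda_s=\Lambda_{s+1/b}$ on each summand over $F_b$.

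The stabilizer $P_\alpha$ of $\Lambda_\bullet^\alpha$ is a parahoric subgroup. The orbit $X_\fa=G/P_\alpha$ depends only on $\fa=W\alpha$, and its set of $T$-fixed points is $\fa$. For $r\in\R$ put
\[
\fg_{\alpha,r}=\{\gamma\in\fg:\gamma\Lambda^\alpha_s\subset\Lambda^\alpha_{s+r}\text{ for all }s\},\qquad \bN_{\alpha,r}=\fg_{\alpha,r}\oplus\Lambda_0^\alpha .
\]
Thus $\fg_{\alpha,r}$ is spanned by the $t^ae_{ij}$ with $a+\alpha_i-\alpha_j\geq r$. For $(\gamma,v)\in\fg\oplus U$ put
\[
X_{\fa,r}(\gamma,v)=\{\Lambda_\bullet\in X_\fa:\ v\in\Lambda_0,\ \gamma\Lambda_s\subset\Lambda_{s+r}\text{ for all }s\}.
\]

\begin{example}\label{ex:hilb}
Write $\widehat\cO_{C,p}=\C[[t]][z]/(f)$, with $f$ a Weierstrass polynomial of degree $N$. Take $E=F$ and $U=F[z]/(f)$, and let $\gamma$ be multiplication by $z$. Then $X_{\Z^N,0}(\gamma,0)=\Sp_\gamma$. The space $X_{\Z^N,0}(\gamma,1)$ consists of the fractional ideals containing $\widehat\cO_{C,p}$. Since $C$ is Gorenstein, duality identifies it with $\coprod_nC_p^{[n]}$ up to nilpotents, see \cite[Appendix B]{PT}.
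\end{example}

One term of a Puiseux series changes the frame in the following way.

\begin{definition}
A {\em step of depth $r$} from a frame $(E,U)$ to a frame $(E',U)$ is given by an element $\sigma\in E'$ with $E'=E[\sigma]$. On each factor of $E'$ we require $\sigma$ to be a constant multiple of $t^r$, possibly zero. The bases are related by
\[
e_{(i,k)}=t^{k/b_i'}e_i',\qquad 0\leq k<b_i'/b_i,
\]
where $F_{b_i}\subset F_{b_i'}$ are the factors of $E$ and $E'$ acting on $e_i'$.
\end{definition}

Objects attached to $E'$ carry a prime. The formula $\alpha_{(i,k)}=\alpha'_i+k/b_i'$ embeds $\R^{N'}$ in $\R^N$ without changing the filtration $\Lambda_\bullet$, and we regard it as an inclusion. The inclusion $T'\subset T$ induces the substitution $u_{(i,k)}\mapsto u_i'$. The next lemma is the case of $GL_N$ of a known property of good elements, compare \cite{KM}. It holds over any algebraically closed extension of $\C$.

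\begin{lemma}\label{lem:hensel}
Consider a step of depth $r$. Let $\gamma'\in\fg'$ have all eigenvalues of valuation $>r$, and put $\gamma=\sigma+\gamma'$. An $E$-norm satisfies $\gamma\Lambda_s\subset\Lambda_{s+r}$ for all $s$ if and only if it is an $E'$-norm and $\gamma'\Lambda_s\subset\Lambda_{s+r}$ for all $s$.
\end{lemma}

\begin{proof}
Every $E'$-norm satisfies $\sigma\Lambda_s\subset\Lambda_{s+r}$. So we only have to show that an $E$-norm with $\gamma\Lambda_s\subset\Lambda_{s+r}$ is an $E'$-norm. We may assume $E=F_b$.

Let $q\geq1$ be minimal with $qr\in\frac1b\Z$. The operator $\theta=t^{-qr}\gamma^q$ preserves every $\Lambda_s$. On each factor of $E'$ we have $\sigma^q=\kappa t^{qr}$ for a constant $\kappa$. This constant determines the minimal polynomial of $\sigma$ on the factor, so different factors have different $\kappa$. On the corresponding summand of $U$, the eigenvalues of $\theta$ reduce to $\kappa$. By Hensel's lemma the idempotents of $E'$ are polynomials in $\theta$ with integral coefficients. Hence they preserve every $\Lambda_s$.

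A factor with $\kappa=0$ equals $F_b$, and there is nothing more to prove for it. On a factor with $\kappa\neq0$ we have $\kappa^{-1}\theta=(1+\sigma^{-1}\gamma')^q$, with $\sigma^{-1}\gamma'$ topologically nilpotent. The binomial series expresses $(1+\sigma^{-1}\gamma')^{-1}$ as a convergent series in $\kappa^{-1}\theta-1$, so this operator preserves every $\Lambda_s$. Thus $\sigma=\gamma(1+\sigma^{-1}\gamma')^{-1}$ maps $\Lambda_s$ into $\Lambda_{s+r}$. It maps onto $\Lambda_{s+r}$ because $\sigma^q=\kappa t^{qr}$. Finally, $t^{1/b'}$ is a constant times a Laurent monomial in $\sigma$ and $t^{1/b}$.
\end{proof}

\subsection{Graded nilpotent pairs}\label{sec:pairs}
Let $M$ be a finite-dimensional complex vector space graded by $\R/\frac1b\Z$, with a homogeneous basis $e_1,\dots,e_N$. Let $L$ be its group of graded automorphisms, and put
\[
Y=\End(M)_r\oplus M_0,\qquad Y^{\rm nil}=\{(\gamma,v)\in Y:\gamma\text{ is nilpotent}\}.
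\]
For $\lambda\in\R^N$ and $c\in\R$, let $Y_{\lambda,c}$ be the span of those $e_{ij}\in Y$ with $\lambda_i-\lambda_j\geq c$ and those $e_i\in Y$ with $\lambda_i\geq0$. For small $c>0$ we call this space $Y_\lambda^+$. The space $Y_{\lambda,c}$ is stable under the parabolic subgroup $L_\lambda$ given by $\lambda_i\geq\lambda_j$. Let $\bar S_{\lambda,c}$ be the pushforward of the dualizing complex along the proper map $L\times^{L_\lambda}Y_{\lambda,c}\to Y$.

For ungraded $M$, the next lemma goes back to Achar and Henderson \cite{AH}.

\begin{lemma}\label{lem:orbits}
For every $L$-orbit in $Y^{\rm nil}$ there is a $\lambda$ with nonzero coordinates such that the orbit meets $Y_\lambda^+$ in a dense subset.
\end{lemma}

\begin{proof}
We first record a lifting property. Let $\gamma,\tilde\gamma\in\End(M)_r$ be nilpotent with the same image $M'$. Then every graded isomorphism $(M',\tilde\gamma)\cong(M',\gamma)$ extends to $M$. Indeed, a homogeneous Jordan basis of $M'$ gives one of $M$ if we lengthen each chain by one and add chains of length one. The number of added chains in each degree is fixed by the graded dimension of $M$. In the same way, if $\gamma$ and $\tilde\gamma$ have the same kernel $M'$, then every graded isomorphism $(M/M',\tilde\gamma)\cong(M/M',\gamma)$ lifts to $M$.

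Now take $(\gamma,v)\in Y^{\rm nil}$, and use induction on $\dim M$.

Suppose first that $v$ lies in $M'=\gamma M$. After conjugating, $M'$ is spanned by basis vectors, and $(\gamma|_{M'},v)$ lies in a space $Y^+_{\lambda'}$ provided by induction for $M'$. Extend $\lambda'$ by giving the remaining basis vectors one very negative value. Then $Y_\lambda^+$ consists of the pairs $(\tilde\gamma,\tilde v)$ with $\tilde\gamma M\subset M'$ and $(\tilde\gamma|_{M'},\tilde v)\in Y_{\lambda'}^+$, and it contains $(\gamma,v)$. A general such pair has $\tilde\gamma M=M'$ and $(M',\tilde\gamma,\tilde v)\cong(M',\gamma,v)$. By the lifting property it is conjugate to $(\gamma,v)$.

Suppose next that $v\notin\gamma M$, and put $M'=\ker\gamma$. Apply induction to $M/M'$, and give the basis vectors of $M'$ one very positive value. A general pair in $Y_\lambda^+$ has kernel $M'$ and is isomorphic to $(\gamma,v)$ modulo $M'$. By the lifting property it is conjugate to $(\gamma,v+w)$ with $w\in M'_0$. Since $Y_\lambda^+$ is stable under translation by $M_0'$, it suffices to show that $(\gamma,v+w)$ is conjugate to $(\gamma,v)$ for general $w$. Choose a homogeneous linear form $\eta$ on $M$ with $\eta(\gamma M)=0$ and $\eta(v)=1$. The map $\xi\mapsto\xi+\eta(\xi)w$ commutes with $\gamma$ and sends $v$ to $v+w$. It is invertible when $\eta(w)\neq-1$.
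\end{proof}

Below, {\em generated} means generated under shifts, cones and direct summands.

\begin{proposition}\label{prop:finite}
The following hold in the $L$-equivariant constructible derived category of $Y$.
\begin{enumerate}
\item Every complex supported on $Y^{\rm nil}$ is generated by the $\bar S_{\lambda,c}$ with $c>0$.
\item Every $\bar S_{\lambda,c}$ with $c<0$ is generated by the $\bar S_{\nu,0}$ for $\nu\in\R^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:orbits} there are finitely many orbits in $Y^{\rm nil}$. Each stabilizer is open in an affine subspace of $\End(M)$, so it is connected. The simple equivariant perverse sheaves on $Y^{\rm nil}$ are therefore the intersection complexes of the orbit closures. Each closure is the image of some $L\times^{L_\lambda}Y^+_\lambda$. By the decomposition theorem, its intersection complex is a shifted summand of the pushforward. This proves (1).

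For (2) we use the Fourier--Sato transform \cite[\S3.7]{KS}. It is an equivalence on conic complexes. Up to shift, it takes the pushforward attached to an $L_\lambda$-stable subspace to the one attached to its annihilator. The dual space $Y^*$ is the space of the same kind built from $M^*=\bigoplus_s(M_s)^*$. For $c<0$, the annihilator of $Y_{\lambda,c}$ lies in $(Y^*)^{\rm nil}$. By the proof of (1), the transform of $\bar S_{\lambda,c}$ is generated by the pushforwards attached to the spaces $(Y^*)_\nu^+$, where $\nu$ has nonzero coordinates. The annihilator of such a space is $Y_{-\nu,0}$.
\end{proof}

The same proof applies to a finite product of pairs $(L,Y)$.

\section{Definition of the complex $K$}\label{sec:def}

Fix a frame, and let $\fa,\fb\subset\R^N$ be $W$-orbits. A {\em kernel} from $\fa$ to $\fb$ is a $W$-equivariant function $\phi:\fa\times\fb\to\kk(u)$ such that each $\phi(\alpha,-)$ has finite support. Kernels are multiplied as matrices:
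\[
(\phi\psi)(\alpha,\xi)=\sum_\beta\phi(\alpha,\beta)\psi(\beta,\xi).
\]
Put $|\alpha|=\sum_i\lfloor b_i\alpha_i\rfloor$, the relative dimension of $\Lambda_0^\alpha$ and $\Lambda_0^0$. A kernel has bidegree $(n,-2k)$ if it is supported where $|\beta|-|\alpha|=n$ and its entries are homogeneous of degree $k$.

For $r\geq r'$ and $i\sim j$, let $n_{ij}(r,r')$ be the number of $a\in\Gamma_i$ with $a+\alpha_i-\alpha_j\geq r$ and $a+\beta_i-\beta_j<r'$. Define
\[
\sm(\alpha,\beta)=\prod_iu_i^{\max(0,\lfloor b_i\alpha_i\rfloor-\lfloor b_i\beta_i\rfloor)},\qquad
\se_{r,r'}(\alpha,\beta)=\sm(\alpha,\beta)\prod_{i\sim j,\ i\neq j}(u_i-u_j)^{n_{ij}(r,r')-n_{ij}(0,0)}.
\]
Since $n_{ii}(r,r')=0$, the function $\se_{r,r'}(\alpha,\beta)$ is the Euler class of $\bN_{\alpha,r}/(\bN_{\alpha,r}\cap\bN_{\beta,r'})$ divided by that of $\fg_{\alpha,0}/(\fg_{\alpha,0}\cap\fg_{\beta,0})$.

A {\em wall} is a hyperplane $\alpha_i-\alpha_j=a$ with $i\sim j$, $i\neq j$ and $a\in\Gamma_i$. Two points are {\em adjacent} if no wall separates them strictly.

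\begin{definition}
Let $r\geq r'$. A kernel $(\fa,r)\to(\fb,r')$ is {\em elementary} if it is supported on the $W$-orbit of one adjacent pair $(\alpha,\beta)$, and its value at this pair is $g\,\se_{r,r'}(\alpha,\beta)$ with $g\in\kk[u]^{W_\alpha\cap W_\beta}$. The category $\cA$ has the pairs $(\fa,r)$ as objects. Its morphisms are the linear combinations of products of elementary kernels. We call $r$ the {\em depth} of $(\fa,r)$.
\end{definition}

\begin{lemma}\label{lem:leading}
Let $r\geq r'$, $\alpha\in\fa$, $\beta\in\fb$ and $g\in\kk[u]^{W_\alpha\cap W_\beta}$. There is a $\phi\in\cA((\fa,r),(\fb,r'))$ with $\phi(\alpha,\beta)=g\,\se_{r,r'}(\alpha,\beta)$, such that every point of the support of $\phi(\alpha,-)$ outside $W_\alpha\beta$ is strictly closer to $\alpha$ than $\beta$ is.
\end{lemma}

\begin{proof}
Cut the segment from $(\alpha,r)$ to $(\beta,r')$ into pieces whose endpoints are adjacent. Multiply the elementary kernels of the pieces, using the polynomial $g$ for the first piece and $1$ for the others. The product is a sum over broken lines from $\alpha$, all of length $\|\beta-\alpha\|$. A line which ends at distance $\|\beta-\alpha\|$ from $\alpha$ is straight. It is then determined by its first piece, so it is a $W_\alpha$-translate of the given segment. The factors $\se$ multiply along the segment, because an affine function changes sign at most once on it.
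\end{proof}

Now consider a step of depth $r$. For a $W$-orbit $\fb$, the set $\fb\cap\R^{N'}$ is a finite union of $W'$-orbits, and it may be empty. For $\phi\in\cA((\fb,r),(\fc,r))$, $\beta\in\fb\cap\R^{N'}$ and $\xi\in\fc\cap\R^{N'}$, put
\begin{equation}\label{eq:bar}
\bar\phi(\beta,\xi)=\Big(\sum_\zeta\phi(\beta,\zeta)\Big)\Big|_{u_{(i,k)}=u_i'}.
\end{equation}
The sum is over the $\zeta\in\fc$ such that $\sum_k\zeta_{(i,k)}=\sum_k\xi_{(i,k)}$ for every $i$.

\begin{definition}\label{def:B}
Given a step of depth $r$ and a number $r'>r$, put
\[
\cB(\fa',\fb)=\bigoplus_{\fb'\subset\fb\cap\R^{N'}}\cA'\big((\fa',r'),(\fb',r)\big),
\]
where $\fb'$ runs over $W'$-orbits. Morphisms of $\cA'$ between objects of depth $r'$ act on the left by multiplication. A morphism $\phi$ of $\cA$ between objects of depth $r$ acts on the right by multiplication by $\bar\phi$.
\end{definition}

Proposition \ref{prop:step} will show that the substitution in \eqref{eq:bar} is defined and that $\cB$ is a bimodule.

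Return to Example \ref{ex:hilb}. The algebra $U$ is a product of $m$ fields $F_b$, one for each branch, and $\gamma\in U$ is an $m$-tuple of Puiseux series. Let $\gamma_{<r}$ be the sum of its terms of exponent $<r$. Choose
\[
0=r_0<r_1<\dots<r_l
\]
such that $\gamma_{<r_l}$ generates $U$ over $F$, and every exponent of $\gamma_{<r_l}$ is among the $r_\nu$. Put $E_\nu=F[\gamma_{<r_\nu}]\subset U$ and $\sigma_\nu=\gamma_{<r_{\nu+1}}-\gamma_{<r_\nu}$.

Two homomorphisms $U\to\overline F$ over $F$ which agree on $\gamma_{<r_{\nu+1}}$ also agree on $\gamma_{<r_\nu}$. Hence $E_{\nu+1}=E_\nu[\sigma_\nu]$. We choose bases starting from $E_l=U$ and going backwards. This gives frames $(E_\nu,U)$, and a step of depth $r_\nu$ from $E_\nu$ to $E_{\nu+1}$. Let $\cA_\nu$ be the category of objects of depth $r_\nu$ for the frame $E_\nu$. Let $\cB_{\nu+1}$ be the $(\cA_{\nu+1},\cA_\nu)$-bimodule of Definition \ref{def:B}.

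The last frame has no walls, and $\se=\sm$ for it. All objects of $\cA_l$ are isomorphic up to a shift of grading, and we keep only the orbit $\mathfrak o$ of $0$. The map
\begin{equation}\label{eq:R}
\phi\mapsto\sum_\beta\phi(0,\beta)\prod_ix_i^{b_i\beta_i},\qquad u_i=x_id_i,
\end{equation}
identifies $\cA_l(\mathfrak o,\mathfrak o)$ with $R_p=\kk[x_1,\dots,x_m,d_1,\dots,d_m]$.

\begin{definition}\label{def:K}
Let $\delta$ be the delta invariant of $p$. The complex $K_p$ is
\[
\cB_l(\mathfrak o,-)\otimes^L_{\cA_{l-1}}\cB_{l-1}\otimes^L_{\cA_{l-2}}\cdots\otimes^L_{\cA_1}\cB_1(-,\Z^N),
\]
with all bidegrees raised by $(\delta,0)$.
\end{definition}

The values of the Puiseux coefficients do not enter this definition. It uses only the numbers $r_\nu$ and the way the fields $E_\nu$ split and ramify.

\begin{example}
For $f=z^b-t^a$ with $a$ and $b$ coprime, take $l=2$ and $r_1=a/b$. The space $\cB_2(\mathfrak o,\fb)$ is a copy of $\kk[x,d]$ if $\fb$ contains a point $(s,s+\frac1b,\dots,s+\frac{b-1}b)$, and it is zero otherwise. The complex $K_p$ is the derived tensor product of this module with $\cA((-,a/b),(\Z^b,0))$.
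\end{example}

\subsection{Sheaves on stacks of infinite type}\label{sec:sheaves}
We use the $\ell$-adic sheaves of Bouthier, Kazhdan and Varshavsky \cite[\S5]{BKV}, through the following properties.

\begin{enumerate}
\item Every stack $\mathcal X$ has a stable $\infty$-category $D(\mathcal X)$ with a dualizing object $\omega$. It is the limit, under $!$-pullback, of the categories $D(X)$ for affine schemes $X$ over $\mathcal X$. If $X=\lim X_i$ with $X_i$ of finite type, then $D(X)$ is the ind-completion of $\operatorname{colim}D^b_c(X_i)$.
\item Suppose that $\pi$ is, locally on the target, ind-proper and of ind-finite presentation. Then $\pi^!$ has a left adjoint $\pi_!$ which satisfies base change \cite[Proposition 5.3.7]{BKV}.
\item Universal homeomorphisms induce equivalences \cite[Corollary 5.3.6]{BKV}. In particular, $D(\mathcal X)$ depends only on the values of $\mathcal X$ on seminormal rings.
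\end{enumerate}
Restrictions and stalks always mean $!$-pullbacks.

For a frame, put $\cN=[(\fg\oplus U)/G]$. Let $\cN_{\geq r}$ be the closed substack where all eigenvalues of $\gamma$ have valuation $\geq r$. The map
\[
\pi_{\alpha,r}:[\bN_{\alpha,r}/P_\alpha]\to\cN
\]
has fibers $X_{\fa,r}(\gamma,v)$ and satisfies the hypothesis of (2). We define
\[
S_{\fa,r}=S_{\alpha,r}=(\pi_{\alpha,r})_!\,\omega .
\]
The map $\pi_{\alpha,r}$ factors through $\cN_{\geq r}$. By adjunction, morphisms out of $S_{\fa,r}$ are the same on $\cN$ and on $\cN_{\geq r}$. Let $\cC_r\subset D(\cN_{\geq r})$ be the subcategory generated by the $S_{\fa,r}$ for all $\fa$.

Two commuting automorphisms will keep track of the gradings. The first is a Frobenius. The curve, its chosen points, local coordinates and Puiseux series are defined over a finitely generated subfield $k_0\subset\C$. For a formal germ we first replace $f$ by a nearby polynomial, which by Hensel's lemma does not change the ring. Let $\Fr$ be an automorphism of $\C$ over $k_0$ which extends a geometric Frobenius element at a closed point of a model of $k_0$. We choose the point so that $\ell$ is invertible and $\tC$ has good reduction there. Then $\Fr$ acts on all our categories and fixes the $S_{\fa,r}$.

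For the second, relative dimension of lattices gives a homomorphism $G\to\Z$, and so a $\Z$-torsor on $\cN$. The lattice $\Lambda_0^\alpha$ trivializes this torsor on $[\bN_{\alpha,r}/P_\alpha]$. Hence tensoring with the associated rank one local system of monodromy $2$ fixes each $S_{\fa,r}$. We say that a class has {\em point degree} $n$ if this automorphism multiplies it by $2^n$. The sign is chosen so that enlarging $\Lambda_0$ by one dimension has point degree $1$.

Call a complex with these two automorphisms {\em pure} if they act locally finitely on its cohomology, the cohomology is the sum of its parts of each point degree, and $\Fr$ has weight $j$ on $H^j$. We need the familiar fact that purity implies formality, compare \cite{CH}.

\begin{lemma}\label{lem:formal}
Consider an iterated derived tensor product of dg bimodules over dg categories, all with compatible actions of the two automorphisms. Suppose that all the complexes involved are pure. Then the product is quasi-isomorphic to the derived tensor product of the cohomology bimodules over the cohomology categories. A class of $\Tor_i$ of internal cohomological degree $j$ has cohomological degree $j-i$ and weight $j$.
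\end{lemma}

\begin{proof}
Consider the complexes with the two automorphisms whose cohomology is locally finite, with integral weights and point degrees. Their $\infty$-category is the product of its subcategories of fixed weight and point degree, and tensor products add these indices. So we may regard such complexes as bigraded complexes, compatibly with tensor products and colimits.

A pure complex has cohomology in a single degree for each weight. Hence the mapping spaces between pure bigraded complexes are discrete, and cohomology is a symmetric monoidal equivalence from them to bigraded vector spaces. This equivalence identifies the categories and bimodules with their cohomologies, all at once. Now apply the bar construction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Proof that $\cA$ computes the Ext groups}
A morphism $\phi:S_{\fa,r}\to S_{\fb,r'}[j]$ acts on the stalks at $(0,0)$, and so on $T$-equivariant homology. By localization, the image of the class of a fixed point has the form
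\begin{equation}\label{eq:kernel}
[\alpha]\mapsto\sum_{\beta\in\fb}\phi(\alpha,\beta)[\beta]\in H_*^T(X_\fb)\otimes_{\kk[u]}\kk(u).
\end{equation}

\begin{proposition}\label{prop:ext}
For $r\geq r'$, the complex $\RHom(S_{\fa,r},S_{\fb,r'})$ is pure. The sum \eqref{eq:kernel} is finite, and it identifies the cohomology of this complex with $\cA((\fa,r),(\fb,r'))$. The identification respects gradings and composition.
\end{proposition}

\begin{proof}
Fix $\alpha\in\fa$. The $P_\alpha$-orbits on $X_\fb$ correspond to the $W_\alpha$-orbits on $\fb$, and we order them by distance from $\alpha$. Reflecting $\beta$ in a wall which separates it from $\alpha$ brings it closer to $\alpha$. So this order refines the Bruhat order, and each initial segment is a closed subvariety $X_\fb^{\leq}$. Put
\[
Z^{\leq}=\{(y,gP_\beta)\in\bN_{\alpha,r}\times X_\fb^\leq:y\in g\bN_{\beta,r'}\}.
\]
By adjunction and base change, our complex is $\RHom(\omega,\operatorname{colim}\mathcal F^\leq)$ on $[\bN_{\alpha,r}/P_\alpha]$, where $\mathcal F^\leq$ is the pushforward of $\omega$ from $Z^\leq$.

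Each $Z^\leq$ is pulled back from a finite-dimensional quotient of $\bN_{\alpha,r}$, and a pro-unipotent subgroup of finite codimension in $P_\alpha$ acts trivially on the resulting model. So $\Ext^*(\omega,\mathcal F^\leq)$ is the equivariant Borel--Moore homology of this model, shifted by twice the dimension of the quotient.

Over the orbit $P_\alpha/(P_\alpha\cap P_\beta)$, the space $Z^\leq$ is a vector bundle with fiber $\bN_{\alpha,r}\cap\bN_{\beta,r'}$. This stratum contributes a free $\kk[u]^{W_\alpha\cap W_\beta}$-module on its fundamental class. The class has cohomological degree $2\deg\se_{r,r'}(\alpha,\beta)$ and point degree $|\beta|-|\alpha|$. All contributions are even and pure, so the long exact sequences break into short ones.

The differences $n_{ij}(r,r')-n_{ij}(0,0)$ are bounded independently of $\beta$. So the degrees of the fundamental classes are bounded below. We can compute $\RHom(\omega,-)$ as a totalization over the affine schemes $\bN_{\alpha,r}\times P_\alpha^k$. Each term commutes with filtered colimits, and the terms for the $\mathcal F^\leq$ are uniformly bounded below. Hence $\RHom(\omega,-)$ commutes with our colimit. This proves purity. It also shows that every class comes from some $Z^\leq$, so \eqref{eq:kernel} is finite.

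The function $\phi(\alpha,\beta)$ is $W$-equivariant, because the map on stalks is $G$-equivariant. Strictly speaking, morphisms act on a completion of $H_*^T(X_\fb)$. As $X_\fb$ is paved by affine spaces, $H^T_*(X_\fb)$ embeds in this completion. The action is $\kk[u]$-linear, so after clearing denominators we see that composition is the product of kernels.

Take a class whose last nonzero contribution comes from the orbit of $\beta$, and equals $g$ times the fundamental class there. Pulling back to $0\in\bN_{\alpha,r}$ multiplies by the Euler class of $\bN_{\alpha,r}/(\bN_{\alpha,r}\cap\bN_{\beta,r'})$. Localizing at $\beta$ divides by the Euler class of the tangent space of the orbit. So $\phi(\alpha,\beta)=g\,\se_{r,r'}(\alpha,\beta)\neq0$, and the map to kernels is injective.

If $\alpha$ and $\beta$ are adjacent, then $P_\alpha\cap P_\beta$ is parahoric and the orbit of $\beta$ is closed. The classes supported over it give the elementary kernels, so the image contains $\cA$. Conversely, Lemma \ref{lem:leading} lets us cancel the last contribution of any class by an element of $\cA$. By induction the image equals $\cA$.
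\end{proof}

\begin{lemma}\label{lem:special}
Let $r\geq r'$, and let $\sigma\in\fg$ commute with a subtorus $T'\subset T$. A morphism $\phi:S_{\fa,r}\to S_{\fb,r'}[j]$ sends the class of each point $\alpha\in\fa\cap X_{\fa,r}(\sigma,0)$ to a class in $H_*^{T'}(X_{\fb,r'}(\sigma,0))$. The pushforward of this class to $X_\fb$ is the restriction to $T'$ of the class \eqref{eq:kernel}.
\end{lemma}

\begin{proof}
The first claim holds because $\phi$ comes from some $Z^\leq$. For the second, pull back along the line $c\mapsto(c\sigma,0)$ and take compactly supported cohomology over the line, $T'$-equivariantly. On $S_{\fb,r'}$ this functor gives the homology of
\[
\big(\mathbb A^1\times X_{\fb,r'}(\sigma,0)\big)\cup\big(\{0\}\times X_\fb\big).
\]
It receives natural transformations from the stalks at $1$ and at $0$. The second is an isomorphism on $S_{\fb,r'}$, since the space retracts to $X_\fb$. The resulting map between the stalks is pushforward along the inclusion. The same holds for $S_{\fa,r}$, and these maps commute with $\phi$ by naturality.
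\end{proof}

\subsection{Proof that the depth can be raised}

\begin{proposition}\label{prop:depth}
For $r\leq r'$, restriction to $\cN_{\geq r'}$ takes $\cC_r$ into $\cC_{r'}$.
\end{proposition}

\begin{proof}
For any pair $(\alpha,s)$, let $Y$ be the quotient of $\bN_{\alpha,s}$ by the subspace defined by strict inequalities, and let $L$ be the reductive quotient of $P_\alpha$. Then $(L,Y)$ is a product of pairs from Section \ref{sec:pairs}, one for each factor of $E$, with $e_i$ placed in degree $\alpha_i$.

Let $\Theta_{\alpha,s}$ be pullback from $[Y/L]$ to $[\bN_{\alpha,s}/P_\alpha]$, followed by $(\pi_{\alpha,s})_!$. For small $\epsilon>0$, the group $P_{\alpha+\epsilon\lambda}$ is the preimage of $L_\lambda$, and $\bN_{\alpha+\epsilon\lambda,s+\epsilon c}$ is the preimage of $Y_{\lambda,c}$. So base change gives
\begin{equation}\label{eq:theta}
\Theta_{\alpha,s}(\bar S_{\lambda,c})\cong S_{\alpha+\epsilon\lambda,\,s+\epsilon c}.
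\end{equation}

The sheaf $S_{\alpha,s}$ depends only on the facet of $(\alpha,s)\in\R^N\times\R$ for the hyperplanes
\[
\alpha_i=a,\qquad\alpha_i-\alpha_j=a\quad(i\neq j),\qquad\alpha_i-\alpha_j=s+a,
\]
where $i\sim j$ and $a\in\Gamma_i$. This arrangement is periodic, and its facets are bounded. Hence the $s$-coordinates of its vertices form a discrete set. Cutting $[r,r']$ into finitely many pieces, we may assume that $r<r'$ and that none of these coordinates lies strictly between $r$ and $r'$. Then a facet which meets one level $s$ with $r<s<r'$ meets every such level. Fix one such $s$.

Consider $S_{\alpha,r}$. Over $\cN_{\geq r'}$, the image of $(\gamma,v)\in\bN_{\alpha,r}$ in $Y$ lies in $Y^{\rm nil}$. So $S_{\alpha,r}$ and $\Theta_{\alpha,r}(\omega_{Y^{\rm nil}})$ have the same restriction to $\cN_{\geq r'}$. By Proposition \ref{prop:finite}(1) and \eqref{eq:theta}, this restriction is generated by the restrictions of the $S_{\beta,s}$ for $\beta\in\R^N$.

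Now consider $S_{\beta,s}$. The closure of its facet contains a point $(\beta_0,r')$. So the facet contains $(\beta_0+\epsilon\lambda,r'+\epsilon c)$ for some $\lambda$, some $c<0$ and all small $\epsilon>0$. By Proposition \ref{prop:finite}(2) and \eqref{eq:theta}, the sheaf $S_{\beta,s}$ is generated by sheaves $S_{\beta_0+\epsilon\nu,r'}$.
\end{proof}

\subsection{Proof that $\cB$ computes a step}
Take a step of depth $r$ and a number $r'>r$. Together with $G'\subset G$, the map $(\gamma',v)\mapsto(\sigma+\gamma',v)$ defines
\[
\tau:\cN'_{\geq r'}\to\cN_{\geq r}.
\]

\begin{proposition}\label{prop:step}
The functor $\tau^!$ takes $\cC_r$ into $\cC'_{r'}$. The dg bimodule $\RHom(S'_{\fa',r'},\tau^!S_{\fb,r})$ is pure, and its cohomology is $\cB$, with the actions given in Definition \ref{def:B}.
\end{proposition}

\begin{proof}
The $E'$-norms in $X_\fb$ form the disjoint union of the closed ind-subvarieties $X'_{\fb'}$, for $\fb'\subset\fb\cap\R^{N'}$. Over $\cN'_{\geq r'}$, this gives a closed embedding of the union of the sources of the maps $\pi'_{\beta',r}$ into the base change of $\pi_{\beta,r}$. By Lemma \ref{lem:hensel} it is bijective on geometric points. Therefore
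\[
\tau^!S_{\fb,r}\cong\bigoplus_{\fb'}S'_{\fb',r}\big|_{\cN'_{\geq r'}}.
\]
Proposition \ref{prop:depth} now gives the first claim. Proposition \ref{prop:ext} gives purity, and identifies the cohomology with $\cB$ as a left module.

It remains to find the right action of $\phi\in\cA((\fb,r),(\fc,r))$. An element of $\cB$ is determined by its effect on the $T'$-equivariant stalks at the origin, and $\tau(0,0)=(\sigma,0)$. So $\phi$ acts by its matrix $\chi$ from the localized homology of $X_{\fb,r}(\sigma,0)=\coprod X'_{\fb'}$ to that of $\coprod X'_{\fc'}$, in the bases of fixed points.

Let $\beta\in\fb\cap\R^{N'}$. By Lemma \ref{lem:special}, the class $\sum_\xi\chi(\beta,\xi)[\xi]$ on $X_\fc$ is the restriction to $T'$ of
\[
\sum_\zeta\phi(\beta,\zeta)[\zeta]\in H_*^T(X_\fc).
\]
Invert all polynomials whose restriction to $T'$ is nonzero. By the localization theorem, both classes then live on the fixed locus $X_\fc^{T'}$.

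A norm in this locus is a direct sum of $E$-norms on the lines $E'e_i'$. For each $i$, the function $\zeta\mapsto\sum_k\zeta_{(i,k)}$ extends to a locally constant function on $X_\fc^{T'}$, namely the volume of the $i$th summand. Push both classes forward to a point from the common level set of these functions through $\xi$. This level set contains no other point of $\R^{N'}$. We find that the sum in \eqref{eq:bar} lies in the localized ring, and that its restriction to $T'$ is $\chi(\beta,\xi)$. So $\chi=\bar\phi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Start with one singular point. Let $S_0=S_{\Z^N,0}$ for the first frame and $S_l=S_{\mathfrak o,r_l}$ for the last. Let $\mathcal S$ be the pullback of $S_0$ along the composite of all the maps $\tau$. By Proposition \ref{prop:step}, $\mathcal S$ lies in the category generated by $S_l$.

Suppose that a category is generated by a set of objects $S_a$, with dg category of morphisms $\mathcal E$. For any exact functor $\Phi$ to complexes, the natural map
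\[
\Phi(S_\bullet)\otimes^L_{\mathcal E}\RHom(S_\bullet,\mathcal F)\to\Phi(\mathcal F)
\]
is an isomorphism, since it is one on the generators. We apply this once for each frame. The categories and bimodules which appear are pure by Propositions \ref{prop:ext} and \ref{prop:step}. If $\Phi$ is compatible with the two automorphisms and $\Phi(S_l)$ is pure, Lemma \ref{lem:formal} gives
\begin{equation}\label{eq:master}
\Phi(\mathcal S)\cong H^*\big(\Phi(S_l)\big)\otimes^L_{R_p}K_p ,
\end{equation}
apart from the shift by $\delta$ in Definition \ref{def:K}. This isomorphism commutes with the right action of $\Ext^*(S_0,S_0)$.

{\em Finiteness.} Take $\Phi=\RHom(S_l,-)$. The ring $\Ext^*(S_l,S_l)=R_p$ is noetherian and $\mathcal S$ is generated by $S_l$. So the total cohomology of $K_p$ is finitely generated. Since $R_p$ is a polynomial ring, $K_p$ has a finite free model.

{\em Parts (2) and (3).} Put $\gamma_l=\gamma-\gamma_{<r_l}$, and let $\Phi$ be the stalk at $(\gamma_l,1)$. We measure point degrees from the lattice $\widehat\cO_{C,p}$. By Example \ref{ex:hilb}, $\Phi(\mathcal S)$ is the chain complex of $\coprod_nC_p^{[n]}$. The space $\Phi(S_l)$ is the homology of the discrete set of fractional ideals of the normalization which contain $1$. This is $\kk[x]$, with its generator in point degree $\delta$. The $d_i$ act by zero for degree reasons. So \eqref{eq:master} gives (2). The stalk at $(\gamma_l,0)$ gives (3) in the same way.

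{\em Part (1).} Let $\Sigma\subset C$ consist of the singular points and the smooth points $c_i$ which define $x_i$ and $d_i$. Choose one sequence $r_\nu$ for all points of $\Sigma$, and take the products of their frames. By Proposition \ref{prop:ext} and the K\"unneth formula, the categories and bimodules of the product are the tensor products of those of the factors. So \eqref{eq:master} holds for the complex $\bigotimes_{p\in\Sigma}K_p$. At a smooth point we take $N=1$, and then $K_{c_i}=\kk[x_i,d_i]$.

Let $\cM$ be the stack of pairs $(\mathcal L,v)$, where $\mathcal L$ is a line bundle on $C\setminus\Sigma$ and $v$ is a section which is nonzero on every component of every fiber. We require $\mathcal L$ to be trivial on the punctured formal branches at $\Sigma$, \'etale locally on the base. Restriction to these branches, together with the operator $\gamma_l$, maps $\cM$ to the stack $\cN_{\geq r_l}$ of the last frame. The $\Z$-torsor is trivial on $\cM$: to a lattice we assign the Euler characteristic of the sheaf glued from it and $\mathcal L$, minus $\chi(\cO_C)$.

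By formal gluing, the base change to $\cM$ of the map defining $S_l$ parametrizes line bundles on $\tC$ with a section that is nonzero on each component. This is $\coprod_n\tC^{[n]}$, and $\tC^{[n]}$ has point degree $n+\sum_p\delta_p$.

Likewise, the base change of the map defining $S_0$ parametrizes rank one torsion-free sheaves on $C$ with a section of finite cokernel, subject to the triviality condition. Without that condition, this functor is $\coprod_nC^{[n]}$ by \cite[Appendix B]{PT}, and $C^{[n]}$ has point degree $n$. The condition is automatic over a seminormal ring $B$, because then
\[
\operatorname{Pic}B((t))\cong\operatorname{Pic}B\oplus H^1_{\text{\'et}}(B,\Z)
\]
by \cite[\S3.1]{BC}. By property (3) of Section \ref{sec:sheaves}, we may ignore it.

Let $\Phi$ be restriction to $\cM$, followed by the left adjoint of pullback from a point. This adjoint is defined on the pushforward of $\omega$ from a disjoint union of schemes of finite type, and its value is the chain complex of that union. So $\Phi$ is defined on the category generated by $S_l$. The cohomology of $\Phi(S_l)$ is $V(\tC)$, which is pure, and that of $\Phi(\mathcal S)$ is $V(C)$.

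Under \eqref{eq:R}, the element $x_c$ is the class of the correspondence which enlarges the lattice at $c$ by one. So it acts by adding the point $c$. The element $d_c$ is the fundamental class of the divisor where $v$ lies in the smaller lattice, so it acts by the Gysin map. The same holds for the elements $x_i,d_i$ of $\Ext^*(S_0,S_0)$ acting on $V(C)$. Now \eqref{eq:master} gives the isomorphism in (1), and shows that it commutes with $x_i$ and $d_i$.

{\em Weights.} Fix $n$, and choose the closed point defining $\Fr$ general enough that the Frobenius weights on $H_*(C^{[n]})$ and $H_*(C_p^{[n]})$ agree with Deligne's weights. The formulas for $\gr^W$ then follow from the last sentence of Lemma \ref{lem:formal}. \qed

\section{Example: The curves $z^N=t^{hN}$}\label{sec:example}

\subsection{Description of $K_p$}
Let $p$ be the germ $z^N=t^{hN}$, so that $\delta=h\binom N2$. Write $R=R_p$, and put
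\[
J_h=\bigcap_{i<j}(x_i-x_j,d_i-d_j)^h\subset R,\qquad\Delta=\prod_{i<j}(u_i-u_j).
\]
We use two known results. By Haiman \cite[\S3.8]{H}, the ideal $J_h$ is a free $\kk[d]$-module. Next, let $\sigma$ be $t^h$ times a constant diagonal matrix with distinct entries. By \cite[Theorem 1.1]{K2}, which builds on \cite{GKM1,GKM2}, the map $[\beta]\mapsto x^\beta$ identifies $H_*^T(\Sp_\sigma)$ with $\Delta^{-h}J_h[x^{-1}]$.

\begin{proposition}\label{prop:J}
The complex $K_p$ is quasi-isomorphic to the ideal $J_h$, with bidegrees raised by $(\delta,2\delta)$.
\end{proposition}

\begin{proof}
Take $r_1=h$ and $r_2=h+1$, so that $E_1=F$ and $E_2=F^N$. Choose $\alpha\in(0,1)^N$ with distinct coordinates, and let $\fa=W\alpha$. Then $W_\alpha$ is trivial.

For any three points, $\sm(\beta_1,\beta_3)$ divides $\sm(\beta_1,\beta_2)\sm(\beta_2,\beta_3)$. So every morphism of $\cA$ has entries in $\sm\cdot\kk[u][\Delta^{-1}]$. Since $\se_{h,h}=\sm$, the morphisms of $\cA_1$ have entries in $\sm\cdot\kk[u]$. By Lemma \ref{lem:leading}, the map $\phi\mapsto\phi(\alpha,-)$ identifies $\cA_1(\fa,\fb)$ with the space of all finitely supported functions on $\fb$ with values in $\sm(0,-)\kk[u]$. This space is $\cB_2(\mathfrak o,\fb)$. Hence $\cB_2(\mathfrak o,-)$ is a representable right module, and up to the shift
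\[
K_p=\cA\big((\fa,h),(\Z^N,0)\big).
\]
The map $\phi\mapsto\sum_\beta\phi(\alpha,\beta)x^\beta$ embeds this space $R$-linearly in $\kk(u)[x^{\pm1}]$. We claim that its image is $\Delta^{-h}J_h$. As $\Delta^{-h}$ has bidegree $(0,2\delta)$, this will finish the proof.

By Lemma \ref{lem:special}, the image lies in $H_*^T(\Sp_\sigma)=\Delta^{-h}J_h[x^{-1}]$. By the divisibility by $\sm$, it also lies in $\Delta^{-h}R$. The ideals defining $J_h$ are primary and their radicals contain no $x_i$, so the image lies in $\Delta^{-h}J_h$.

Conversely, take $\sum g_\beta x^\beta\in\Delta^{-h}J_h$, and let $\beta$ be a point of its support farthest from $\alpha$. Let $k_{ij}$ be the number of integers strictly between $\alpha_i-\alpha_j$ and $\beta_i-\beta_j$. Then
\[
\se_{h,0}(\alpha,\beta)=\pm\,\sm(\alpha,\beta)\prod_{i<j}(u_i-u_j)^{-\min(k_{ij},h)}.
\]
Fix $i<j$, and consider the terms whose monomials are $x^\beta$ times a power of $x_i/x_j$. By the choice of $\beta$, they lie among $k_{ij}+1$ consecutive powers, with $x^\beta$ at one end. The ideal $(x_i/x_j-1,u_i-u_j)^h$ is homogeneous for the grading by monomials modulo powers of $x_i/x_j$. So it contains $\Delta^h$ times the sum of these terms.

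If a polynomial of degree at most $k$ in a variable $X$ lies in $(X-1,u_i-u_j)^h$, then its coefficient of $X^k$ is divisible by $(u_i-u_j)^{\max(0,h-k)}$. We apply this to each pair $i<j$. Since $\sm(\alpha,\beta)$ also divides $\Delta^hg_\beta$, we get $g_\beta\in\se_{h,0}(\alpha,\beta)\kk[u]$. By Lemma \ref{lem:leading} we can remove this term at the cost of terms closer to $\alpha$. The claim follows by induction.
\end{proof}

\begin{example}
For a node, $K_p$ is the complex $R\to R^2$ with entries $x_1-x_2$ and $d_2-d_1$. The generators of $R^2$ have bidegrees $(0,0)$ and $(2,2)$, and the relation has bidegree $(1,0)$. On an irreducible nodal cubic both entries act by zero on $V(\mathbb P^1)$. So Theorem \ref{thm:main} gives the Poincar\'e series
\[
\sum_{n,j}\dim H_j(C^{[n]})\,q^ns^j=\frac{1+qs+q^2s^2}{(1-q)(1-qs^2)},
\]
in agreement with \cite{MY,MS}. The term $qs$ comes from $\Tor_1$, and it is the class of weight zero in $H_1(C)$.
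\end{example}

\subsection{Computation of the module $V$}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We have $V(\tC)=\kk[x,y]=R\otimes_{\kk[d]}\kk[y]$, with $d_i=\partial_{y_i}$. Since $J_h$ is free over $\kk[d]$, Theorem \ref{thm:main} and Proposition \ref{prop:J} give
\[
V(C)\cong J_h\otimes_{\kk[d]}\kk[y],
\]
with bidegrees raised by $(\delta,2\delta)$. Let $D=\prod_{i<j}(d_i-d_j)$. Multiplication by $D^h\in J_h$ induces a map $\kk[x,y]\to V(C)$ which preserves bidegrees. Its graded dual is the map
\[
\Hom_{\kk[d]}(J_h,\kk[d])\to\Hom_{\kk[d]}(R,\kk[d]).
\]
This map is injective, and its image consists of the $\lambda$ with $\lambda(J_h)\subset D^h\kk[d]$.

The last condition can be checked at each prime $(d_i-d_j)$ of $\kk[d]$, where $J_h$ becomes $(x_i-x_j,d_i-d_j)^h$. It then says that
\[
\lambda\big((x_i-x_j)^kR\big)\subset(d_i-d_j)^k\kk[d]\qquad(1\leq k\leq h).
\]
Equivalently, $\lambda$ annihilates $(x_i-x_j)^k\ker(\partial_{y_i}-\partial_{y_j})^k$. Thus $\kk[x,y]\to V(C)$ is surjective, with the kernel stated in the theorem.

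It remains to identify $\mu_\pm$. The operators $\sum y_i$ and $\sum\partial_{x_i}$ preserve this kernel. By \cite{K1}, they have the same commutators with the $x_i$ and $d_i$ as $\mu_+$ and $\mu_-$ do. So the two differences commute with all $x_i$ and $d_i$, and it suffices to show that they vanish on $\kk[y]=\bigoplus_nH_{2n}(C^{[n]})$. The difference $\mu_--\sum\partial_{x_i}$ vanishes there because $H_{2n}(C^{[n-1]})=0$. The difference $\mu_+-\sum y_i$ raises the degree in $\kk[y]$ and commutes with every $\partial_{y_i}$, so it vanishes by induction on the degree.
\end{proof}

\end{document}
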